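\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\e}{\varepsilon}
\newcommand{\dF}{d_{\mathcal F}}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Euclidean structure under a scalar curvature bound]{Euclidean Structure of Manifolds Under an Integral Lower Bound on Scalar Curvature}
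\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed oriented Riemannian manifold of dimension $n\ge3$ with bounds on its volume, its diameter, and the $L^{n/2}$ norm of the negative part of its scalar curvature. We show that it can be cut along a hypersurface of bounded area into two parts. One part embeds almost isometrically in $\R^n$, and the other is close to zero in the intrinsic flat distance. No Ricci, isoperimetric, entropy, topological or spin hypothesis is made. As consequences we obtain almost Euclidean charts of definite size, and a volume preserving compactness theorem after excision whose limits have multiplicity one.
\end{abstract}

\maketitle

\section{Introduction}

Bounds on Ricci curvature come with a structure theory. By work of Anderson \cite{And} and Petersen \cite{Pet}, manifolds with suitable curvature and noncollapsing bounds are covered by almost Euclidean charts of definite size, and they form a precompact class. Allen, Bryden and Kazaras \cite{ABK} combined this theory with the harmonic function identities of \cite{Ste,BKKS}. They proved H\"older stability of the three-dimensional positive mass and torus rigidity theorems, assuming an isoperimetric inequality and an $L^3$ bound on Ricci curvature. For the positive mass theorem, Dong--Song \cite{DS} and, in all dimensions, Wang--Zhang \cite{WZ} have since proved stability without such hypotheses, after excising a region with small boundary. These stability theorems concern manifolds that nearly attain equality in a rigidity statement. A more basic question is whether a lower bound on scalar curvature has a structure theory of its own, away from any equality case.

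The compactness conjecture of Gromov and Sormani \cite{Sor} is one form of this question. It concerns closed $3$-manifolds with nonnegative scalar curvature, bounded volume and diameter, and no small minimal surfaces. It predicts subsequential intrinsic flat convergence, without loss of volume, to a space with Euclidean tangent cones almost everywhere. Wenger's theorem \cite{Wen} provides a limit with no curvature hypothesis, but in such a limit sheets may cancel or merge, and tangent spaces need not be Euclidean. Scalar curvature bounds alone prevent neither cancellation \cite{SW} nor the shortening of distances by drawstrings \cite{KX}, so part of the manifold has to be discarded. Earlier compactness theorems use additional structure, such as symmetry \cite{PTW} or almost Euclidean entropy \cite{LNN}. Recent work on the persistence of scalar curvature bounds \cite{MY,IF1,IF2} takes convergence as a hypothesis.

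We prove a structure theorem for the following class. Write $R^-=\max(0,-R)$ for the negative part of the scalar curvature.

\begin{defn}
For $n\ge3$ and $\Lambda,V,D>0$, let $\mathcal N(n,\Lambda,V,D)$ be the class of closed connected oriented Riemannian $n$-manifolds $(M,g)$ with
\[
\|R^-\|_{L^{n/2}}\le\Lambda,\qquad \operatorname{Vol}(M)\le V,\qquad \operatorname{Diam}(M)\le D.
\]
A smooth map $u$ to $\R^n$ is \emph{$\e$-isometric} on a set if it preserves orientation and $|u^*g_{\mathbb E}-g|_g<\e$ there.
\end{defn}

Below, $\dF(Z,0)$ is the intrinsic flat distance \cite{SW} from a domain $Z\subset M$, with the distance restricted from $M$, to the zero space.

\begin{thm}\label{main}
Given $n,\Lambda,V,D$ and $\e\in(0,1)$, there is a constant $A$ with the following property. Every $(M,g)\in\mathcal N(n,\Lambda,V,D)$ contains a compact smooth domain $\Omega$, possibly empty or disconnected, such that
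\begin{enumerate}
\item there is an $\e$-isometric embedding $u:\Omega\to\R^n$;
\item $|u|\le A$ and $\displaystyle |\partial\Omega|+\int_\Omega\big(|\nabla^2u|^2+|R|\big)\,dV\le A$;
\item $\dF(M\setminus\Omega,0)<\e$.
\end{enumerate}
\end{thm}

\begin{rmrk}
The theorem applies in particular under a pointwise bound $R\ge-\Lambda$. If $M$ has a $1$-Lipschitz map of nonzero degree to a closed oriented $n$-manifold $N$, then (3) forces $|\Omega|\ge|N|-C(N)\e$. In general the discarded part can have large volume, as when $M$ consists of many tiny spheres joined by necks. The constant $A$ comes from a compactness argument and is not explicit.
\end{rmrk}

The first consequence is a scalar curvature counterpart of the lower bound on harmonic radius behind the compactness used in \cite{ABK}.

\begin{cor}\label{cubes}
There is $r=r(n,\Lambda,V,D,\e)>0$ such that every $M\in\mathcal N(n,\Lambda,V,D)$ contains finitely many disjoint open sets with the following properties. Each is carried by an $\e$-isometric embedding onto a perforated cube $(0,r)^n\setminus Z$, where
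\[
|Z|\le\e r^n,\qquad |\partial Z\cap(0,r)^n|\le\e r^{n-1}.
\]
The complement of their union is within intrinsic flat distance $\e$ of zero.
\end{cor}

The second is a compactness theorem in every dimension.

\begin{cor}\label{compact}
Let $M_i\in\mathcal N(n,\Lambda,V,D)$, and let $\Omega_i,u_i$ be given by Theorem \ref{main}. Give $\Omega_i$ the length metric of $u_i^*g_{\mathbb E}$, truncated at $2A$. Then a subsequence converges in the intrinsic flat sense, with convergence of volumes. Almost everywhere, the limit has multiplicity one and Euclidean tangent spaces.
\end{cor}

This is not the Gromov--Sormani conjecture as stated. We assume nothing about minimal surfaces, but we excise a domain and change the metric by a factor close to one. We make no claim about the scalar curvature of the limit.

The proof uses several existing ideas. The Schoen--Yau identity \cite{SY} shows that passing to a graph adds the square of its second fundamental form to the scalar curvature. It gives Hessian bounds in \cite{WZ}, and a measure preserving version is used in \cite{OAI}. We stretch the metric only by a bounded factor, which allows graphs whose mean curvature is merely bounded. Our degree estimate uses Gromov's $\mu$-bubbles \cite{Gro}, with singular sets handled in the spirit of \cite{BHHSZ,BW,BZ}; a related degree estimate for bands is in \cite[Section 5]{OAI}. Cutting along level sets of the Gram matrix follows \cite{DS}. These tools give only an immersion, which could be a covering branched along a dense set hidden in the cut. The main new step excludes such branching through the spectral gap of the harmonic oscillator.

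Section \ref{s:back} collects background, and Section \ref{s:degree} proves the degree estimate. Section \ref{s:hess} derives Hessian bounds outside a set that is invisible to Jacobians. Section \ref{s:coord} builds coordinates, and Section \ref{s:inj} shows that they can be made injective. The main results are proved in Section \ref{s:proofs}.

\section{Background}\label{s:back}

We write $|S|$ for volume or area, and $\Per(S)$ for perimeter. For $F:M\to\R^n$ put $\omega_F=dF^1\wedge\dots\wedge dF^n$. A smooth $F$ is \emph{admissible} if $|F^j|\le1$ and $|dF^j|\le1$ for every $j$. Then $|\omega_F|\le1$.

For a smooth function $w$, let $\dv_w$ and $\Delta_w$ be the divergence and Laplacian for the measure $e^wdV$. Perelman's weighted scalar curvature $\Sc(g,w)=R-2\Delta w-|dw|^2$ satisfies
\begin{equation}\label{shift}
\Sc(g,w+c\log\rho)=\Sc(g,w)-2c\,\frac{\Delta_w\rho}{\rho}+(2c-c^2)|d\log\rho|^2 .
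\end{equation}

\subsection{Currents}
We use the following facts.
\begin{itemize}
\item Integral current spaces with bounded diameter, mass and boundary mass form a relatively compact set for $\dF$ \cite{Wen}. A convergent sequence embeds in one separable metric space in which the currents converge in flat norm. Mass is lower semicontinuous, and $\dF(X,0)\le\mathbf M(X)$ \cite{SW}.
\item The mass of an integral $n$-current $T$ is the supremum of $\sum_aT(1_{K_a},\pi^a)$, over finitely many disjoint compact sets $K_a$ and $n$-tuples $\pi^a$ of $1$-Lipschitz functions. Almost every tangent space is normed, and the density of $\|T\|$ is the multiplicity times the largest determinant of $n$ covectors of norm at most one \cite[Proposition 2.7, Theorem 9.5]{AK}.
\end{itemize}

\subsection{Bubbles}
Let $w,h$ be smooth functions on an oriented Riemannian $(k+1)$-manifold. A \emph{bubble} is a set $E$ with compact boundary that minimizes
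\[
\mathcal A(E)=\int_{\partial E}e^w+\int_Ehe^w
\]
under compactly supported changes. Its boundary is the union of a smooth hypersurface $\Sigma$ of finite area and a compact set $\cS$ of Hausdorff dimension at most $k-7$, which is empty if $k\le6$ \cite{Tam,Mor}. The weighted mean curvature of $\Sigma$ is $-h$. Since $\Sigma$ is a cycle, a smooth map from a neighborhood of $\partial E$ to $S^k$ has a degree on $\Sigma$.

\subsection{Graphs}
For a function $v$ we write $W=\sqrt{1+|dv|^2}$ and $Y=\nabla v/W$.

\begin{lem}\label{pmc}
Let $M$ be closed, and let $f(x,s)$ be Lipschitz on $M\times\R$ with $\partial_sf\ge c>0$. Then $\dv_wY=f(x,v)$ has a unique $C^2$ solution, which is smooth if $f$ is.
\end{lem}
\begin{proof}
For smooth $f$, the maximum principle bounds $v$. Differentiating the equation at a maximum of $|dv|$ gives $c|dv|^2\le C|dv|$, where $C$ depends on $g$, $w$ and the Lipschitz constant of $f$. The equation is then uniformly elliptic, and the continuity method applies as in \cite{SY}. The Lipschitz case follows by approximation, and uniqueness follows from the maximum principle.
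\end{proof}

\section{Degree Estimates For Bubbles}\label{s:degree}

In this section $E$ is a bubble with $k\ge2$, and along $\partial E$ we assume
\begin{equation}\label{curv}
\Sc(g,w)+h^2-2|dh|\ge Q+\delta|dw|^2,
\end{equation}
where $Q$ is continuous and $0<\delta\le\frac14$. Near $\partial E$ we are given a smooth map $G$ to $S^k$ and a smooth function $\lambda>0$ with
\begin{equation}\label{scale}
|dG|\le\lambda,\qquad|d\lambda|\le\lambda^2 ,
\end{equation}
where $|dG|$ is the operator norm.

\begin{prop}\label{degree}
There is $C=C(k,\delta)$ such that $\displaystyle|\deg G|\le C\int_\Sigma(C\lambda^2-Q)_+^{k/2}$.
\end{prop}

Three lemmas prepare an induction on $k$.

\begin{lem}\label{psi}
There is a smooth $\Psi\ge1$ on $\Sigma$ with $\Delta_w\Psi\le\min\lambda^2$ and $\Psi\to\infty$ at $\cS$. In the metric $\Psi^{1/2}g$, bounded neighborhoods of compact subsets of $\Sigma$ are relatively compact in $\Sigma$.
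\end{lem}
\begin{proof}
If $\cS=\emptyset$, take $\Psi=1$. Otherwise, embed a neighborhood of $\partial E$ isometrically in a Euclidean space. There $\Sigma$ has bounded mean curvature vector. So for $p\in\cS$, $r=|x-p|$ and $q=k-\frac94$,
\[
\Delta_wr^{-q}\le-\tfrac q4r^{-q-2}+Cr^{-q-1}\le C'.
\]
Let $\alpha=k-\frac{27}4>\dim\cS$. For each $m\ge1$, cover $\cS$ by finitely many balls $B(p_{mj},r_{mj})$ centered on $\cS$ with $\sum_jr_{mj}^\alpha\le2^{-m}\min\lambda^2/C'$. Put
\[
\Psi=1+\sum_{m,j}r_{mj}^\alpha|x-p_{mj}|^{-q}.
\]
The series converges smoothly on $\Sigma$ and has the required Laplacian. On $B(p_{mj},2r_{mj})$ we have $\Psi\ge2^{-q}r_{mj}^{-9/2}$. A path entering $B(p_{mj},r_{mj})$ from outside the doubled ball therefore has $\Psi^{1/2}g$-length at least $c\,r_{mj}^{-1/8}$. This tends to infinity with $m$.
\end{proof}

Put $\Gamma=|d\log\Psi|$.

\begin{lem}\label{stab}
For $\xi\in C_c^\infty(\Sigma)$,
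\[
\int_\Sigma(4-2\delta)|\nabla\xi|^2+R_\Sigma\xi^2\ge\int_\Sigma\big(Q+\tfrac14\Gamma^2-\lambda^2\big)\xi^2 .
\]
\end{lem}
\begin{proof}
The second variation of $\mathcal A$ and the Gauss equation give
\[
\int_\Sigma\big(2|\nabla\phi|^2+\Sc(g|_\Sigma,w)\phi^2\big)e^w\ge\int_\Sigma\big(\Sc(g,w)+h^2-2|dh|\big)\phi^2e^w .
\]
Set $\phi=e^{-w/2}\xi$ and $X=\nabla\xi-\frac12\xi\nabla w=e^{w/2}\nabla\phi$. After an integration by parts, the left side is $\int4|\nabla\xi|^2+R_\Sigma\xi^2-2|X|^2$. We use one copy of $|X|^2$ in the inequality $|X|^2+\delta|\nabla w|^2\xi^2\ge2\delta|\nabla\xi|^2$. For the other,
\[
\int|\nabla\phi|^2e^w\ge-\int\frac{\Delta_w\Psi^{1/2}}{\Psi^{1/2}}\phi^2e^w\ge\int\big(\tfrac14\Gamma^2-\lambda^2\big)\xi^2.\qedhere
\]
\end{proof}

The compact set $G(\cS)$ has measure zero, so we can choose antipodal points $p_\pm\notin G(\cS)$. Put $s=\langle G,p_+\rangle$. Let $U=\{\dist(\cdot,\cS)<r\}\cap\Sigma$, with $r$ so small that $G(\overline U)$ misses $p_\pm$.

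\begin{lem}\label{barrier}
There are a compact smooth domain $\cD\subset\{|s|<\frac12\}\cup U$ in $\Sigma$, with $\partial\cD=\partial_-\sqcup\partial_+$, and a smooth function $h'$ on its interior, such that $h'\to\pm\infty$ at $\partial_\pm$ and
\begin{equation}\label{ricc}
|dh'|\le\tfrac14h'^2+C\lambda^2+\tfrac3{10}(|h'|+\lambda)\Gamma
\end{equation}
with an absolute constant $C$. Moreover, $\partial_-$ bounds a compact region of $\Sigma$ outside $\cD$ that contains $G^{-1}(p_-)$ and misses $G^{-1}(p_+)$.
\end{lem}
\begin{proof}
We first build a function with values in $[-\infty,\infty]$ that satisfies, almost everywhere on the set where it is finite,
\begin{equation}\label{ricc0}
|db|\le\tfrac18b^2+C\lambda^2+\tfrac14(|b|+\lambda)\Gamma .
\end{equation}
By \eqref{scale}, this holds for $b_0=100\lambda\tan(\pi s)$, extended by $\pm\infty$ on $\{\pm s\ge\frac12\}$. If $\cS=\emptyset$, put $b=b_0$.

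Otherwise let $d=\dist(\cdot,\cS)$. The following functions also satisfy \eqref{ricc0}.
\begin{itemize}
\item $b_1=-8/(r-d)$ on $U$, and $-\infty$ elsewhere.
\item $b_2=\frac14(\min\lambda)\log\Psi-c$, with $c$ so large that $b_2<-16/r$ on $\{d\ge r/2\}$. The set $B=\{b_2\le1\}$ is compact.
\item $b_3=8\Psi^{1/4}/(L-t)$ on $\{t<L\}$, and $+\infty$ elsewhere. Here $t$ is the $\Psi^{1/2}g$-distance to $B$, and $L$ is so large that $b_3<1$ on $B$.
\end{itemize}
Let $b_*$ equal $b_1$ on $\{d\ge r/2\}$, $\max(b_1,b_2)$ on the rest of $B$, and $\max(1,b_3)$ outside $B$. These definitions match along the interfaces. By Lemma \ref{psi}, $b_*=+\infty$ near $\cS$. Put $b=\max(b_0,b_*)$.

In both cases, $b=+\infty$ near $\cS$ and on $\{s\ge\frac12\}$, and $b=-\infty$ on $\{s\le-\frac12\}\setminus U$. The function $\vartheta=\arctan b$ is Lipschitz and is constant outside a compact set. Inequality \eqref{ricc0} bounds $|d\vartheta|$ by a positive continuous function of $x$ and $\vartheta\in[-\frac\pi2,\frac\pi2]$. Take a constant slightly larger than one, and multiply it by a sufficiently fine mollification of $\vartheta$. For a generic choice, the resulting function $\vartheta'$ has $\pm\frac\pi2$ as regular values, and $\cD=\{|\vartheta'|\le\frac\pi2\}$ lies in $\{|b|<\infty\}$. Then $h'=\tan\vartheta'$ satisfies \eqref{ricc}. The region in the last assertion is $\{\vartheta'\le-\frac\pi2\}$.
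\end{proof}

\begin{proof}[Proof of Proposition \ref{degree}]
Let $k=2$, and consider a component of $\Sigma$ on which $G$ has degree $d\ne0$. Then $\int\lambda^2\ge4\pi|d|$. Lemma \ref{stab} with $\xi=1$ and Gauss--Bonnet give $\int(Q-\lambda^2)\le8\pi$. Hence $\int(4\lambda^2-Q)\ge4\pi|d|$, and we sum over components.

Let $k\ge3$, and put $C'=C(k-1,\delta/4)$. Away from the preimages of $p_\pm$, let $G'$ be $G$ followed by projection to the equator, and let $\lambda'=2\lambda/\sqrt{1-s^2}$. This pair satisfies \eqref{scale}. By \eqref{ricc},
\[
h'^2-2|dh'|\ge-\tfrac15\Gamma^2-C_0\lambda^2
\]
with $C_0$ absolute. Put $K=C'+C_0+1$, $a=4-\delta$ and $p=\frac{k+2}{k-2}$.

\emph{A new weight.} Enlarge $\cD$ slightly to a smooth domain $\cD'\subset\{|s|<\frac12\}\cup U$. For small $\tau>0$, solve
\[
-a\Delta\rho+\big(R_\Sigma-K\lambda'^2-\tfrac15\Gamma^2\big)\rho+\rho^p=\tau\ \text{ in }\cD',\qquad\rho=0\ \text{ on }\partial\cD'.
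\]
Zero is a subsolution and large constants are supersolutions, so there is a solution that is positive in the interior. Multiply by $\rho$ and use Lemma \ref{stab}:
\[
\int\delta|\nabla\rho|^2+\tfrac1{20}\Gamma^2\rho^2+\rho^{p+1}\le\int(K\lambda'^2+\lambda^2-Q)\rho^2+\tau\int\rho .
\]
Outside $U$ we have $\lambda'\le3\lambda$. On $U$, the functions $\lambda'$ and $Q$ stay bounded as $r\to0$, while $|U|\to0$. Young's inequality gives
\begin{equation}\label{energy}
I:=\int_{\cD'}|\nabla\rho|^2+\Gamma^2\rho^2+\rho^{p+1}\le C\int_\Sigma(C\lambda^2-Q)_+^{k/2}+o(1)\qquad(r,\tau\to0).
\end{equation}
For $w'=\frac a2\log\rho$, formula \eqref{shift} gives
\[
\Sc(g|_\Sigma,w')+h'^2-2|dh'|\ge(C'+1)\lambda'^2-\rho^{p-1}+\tfrac\delta4|dw'|^2 .
\]

\emph{A new bubble.} Minimize $\mathcal A$ for $(w',h')$ among subsets of $\cD$ that contain a neighborhood of $\partial_-$ and avoid a neighborhood of $\partial_+$. Since $|h'|\to\infty$, hypersurfaces parallel to $\partial\cD$ and close to it are barriers. So a minimizer $E'$ exists, and its boundary $\Sigma'$ is compact in the interior of $\cD$. By the last assertion of Lemma \ref{barrier}, $G'$ has degree $\pm\deg G$ on $\Sigma'$. The inductive hypothesis gives
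\[
|\deg G|\le C'\int_{\Sigma'}(\rho^{p-1}-\lambda^2)_+^{(k-1)/2}\le C'\int_{\Sigma'}\chi,\qquad
\chi=\rho^{\frac{2(k-1)}{k-2}}\,\beta\big(\rho^{\frac2{k-2}}/\lambda\big).
\]
Here $\beta$ is a cutoff that vanishes below $\frac12$ and equals $1$ above $1$.

\emph{A trace inequality.} Let $\zeta\ge0$ be Lipschitz and supported in $\{h'\ge-\lambda\}$. Compare $E'$ with $E'\setminus\{\zeta>c\}$ and integrate in $c$. This gives
\[
\int_{\Sigma'}\zeta e^{w'}\le\int_{\cD}(|d\zeta|+\lambda\zeta)e^{w'}.
\]
The same holds for $\zeta$ supported in $\{h'\le\lambda\}$, by comparison with $E'\cup\{\zeta>c\}$. Split $\chi e^{-w'}$ into two such functions, using a partition of unity in $h'/\lambda$. By \eqref{ricc}, $|d(h'/\lambda)|\le C(\lambda+\Gamma)$ where $|h'|\le\lambda$. Also $\lambda\le2\rho^{2/(k-2)}$ on the support of $\chi$. Therefore
\[
\int_{\Sigma'}\chi\le C\int_{\cD}\rho^{\frac k{k-2}}\big(|\nabla\rho|+\Gamma\rho\big)+\rho^{\frac{2k}{k-2}}\le CI .
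\]
Let $r,\tau\to0$ in \eqref{energy}.
\end{proof}

\begin{cor}\label{fill}
Let $E$ be a bubble in a closed oriented $n$-manifold that satisfies \eqref{curv} with $Q>0$. For admissible $F$,
\[
\Big|\int_E\omega_F\Big|\le C(n,\delta)\int_\Sigma Q^{-1/2}.
\]
\end{cor}
\begin{proof}
For $y$ outside the null set $F(\partial E)$, the pair $G_y=(F-y)/|F-y|$, $\lambda=\sqrt n/|F-y|$ satisfies \eqref{scale}. The degree of $G_y$ is the degree of $F|_E$ over $y$. Hence
\[
\Big|\int_E\omega_F\Big|\le\int|\deg G_y|\,dy\le C\int_\Sigma\int_{|F-y|^2\le C/Q}|F-y|^{1-n}\,dy\le C\int_\Sigma Q^{-1/2}.\qedhere
\]
\end{proof}

\section{Integral Estimates For Graphs of Bounded Mean Curvature}\label{s:hess}

We first turn the Hessian of a function into scalar curvature, while changing the metric only by a bounded factor.

\begin{lem}\label{stretch}
Let $v$ and $w$ be smooth, and put $H=\dv_wY$ and $a=W^{-3}|\nabla^2v|$. Define
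\[
g'^{-1}=g^{-1}-\tfrac12Y\otimes Y,\qquad w'=w+\tfrac12\log\big(1-\tfrac12|Y|^2\big).
\]
Then $g\le g'\le2g$, $e^{w'}dV_{g'}=e^wdV_g$, $|dw'-dw|\le a$, and
\[
\Sc(g',w')\ge\Sc(g,w)+\tfrac14a^2-\tfrac12H^2+\dv_w(HY).
\]
\end{lem}
\begin{proof}
The first three assertions are direct. The last is trivial in the interior of the critical set, so by continuity we may assume $\tau=|dv|>0$. Write $g=\tau^{-2}dv^2+\gamma$ and $e^wdV_g=\mu\,dv\,dA_\gamma$. Let a dot denote $\partial_v$, and put $\kappa=\frac12\dot\gamma$ and $b=\partial_v\log(\mu\sqrt{\det\gamma})$. The level sets have second fundamental form $\tau\kappa$ and weighted mean curvature $\tau b+\dot\tau$. The Gauss equation and the variation of mean curvature give
\begin{align*}
\Sc(g,w)&=\Sc(\gamma,\log\mu)-|\nabla^\gamma\log\tau|^2-2\tau\partial_v(\tau b+\dot\tau)-(\tau b+\dot\tau)^2-\tau^2|\kappa|^2\\
&=\Sc(\gamma,\log\mu)-|\nabla^\gamma\log\tau|^2+\dot\tau^2-\mathcal P(\tau^2),
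\end{align*}
where $\mathcal Pq=\ddot q+2b\dot q+(2\dot b+b^2+|\kappa|^2)q$ is linear in $q$.

Write $Y=y\,\partial_v$, so that $y=\tau^2/W$ and $H=\dot y+by$. The change $(g,w)\mapsto(g',w')$ fixes $\gamma$ and $\mu$, and replaces $\tau^2$ by $\tau'^2=\tau^2-\frac12y^2$. Since $\mathcal P(y^2)=2Y(H)+H^2+\dot y^2+y^2|\kappa|^2$, the change in $\Sc$ is
\[
Y(H)+\tfrac12H^2+\tfrac12y^2|\kappa|^2+\big(\dot\tau'^2+\tfrac12\dot y^2-\dot\tau^2\big)+\big(|\nabla^\gamma\log\tau|^2-|\nabla^\gamma\log\tau'|^2\big).
\]
The first two terms equal $\dv_w(HY)-\frac12H^2$. For the others, use an orthonormal frame with $e_1=\nabla v/\tau$ and indices $j,l\ge2$.
\begin{itemize}
\item We have $y^2|\kappa|^2=W^{-2}\sum v_{jl}^2$.
\item Put $\sin\alpha=\tau/(\sqrt2W)$. Then $(\tau',y/\sqrt2)=\tau(\cos\alpha,\sin\alpha)$, so the first bracket equals $\tau^2\dot\alpha^2\ge\frac12W^{-6}v_{11}^2$.
\item We have $\nabla^\gamma\log\tau'=(1-\theta)\nabla^\gamma\log\tau$, where $\theta=\tau^2/(2W^4\cos^2\alpha)\in[\tau^2/(2W^4),1]$. So the second bracket is at least $\frac12W^{-4}\sum v_{1j}^2$.
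\end{itemize}
These three contributions add up to at least $\frac14a^2$.
\end{proof}

The next proposition is the only place where a lower bound on $R$ is converted into an estimate. The function $v$ is subject to nothing but a bound on its mean curvature. This generality is needed in Section \ref{s:inj}.

\begin{prop}\label{thick}
Given $V,A,\theta>0$, there is $C=C(n,V,A,\theta)$ with the following property. Let $M$ be closed and oriented, with $R\ge-1$ and $|M|\le V$. Let $\Per(S)\le A$, and let $v\in C^2(M)$ satisfy $|\dv Y|\le A$. Then there are a set $S'\subset S$ and a smooth $\chi:M\to[0,1]$ such that
\begin{enumerate}
\item $\displaystyle\Per(S')+\int_M|d\chi|^2+\int_{\{\chi>0\}}\big(|R|+W^{-6}|\nabla^2v|^2\big)\le C$;
\item $\chi=1_{S'}$ outside a set of volume at most $\theta$;
\item $\big|\int_{S\setminus S'}\omega_F\big|\le\theta$ for every admissible $F$.
\end{enumerate}
\end{prop}
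\begin{proof}
By approximation, we may assume that $v$ is smooth. It suffices to prove (2) and (3) with $C(n)\theta$ in place of $\theta$. All volume integrals and divergences below refer to $dV_g$.

\emph{Step 1: two stretchings.} Apply Lemma \ref{stretch} to $(g,0)$ and $v$, obtaining $(g_1,w_1)$ and $a$. Choose a smooth $f:M\to[0,1]$ with $\|f-1_S\|_{L^1}\le\theta$ and $\int|df|\le A+1$. In $(g_1,w_1)$, solve $\dv Y_0=\kappa(v_0-f)$ by Lemma \ref{pmc}. Then $0\le v_0\le1$. Since $v_0$ minimizes the associated convex functional,
\[
\int(W_0-1)+\tfrac\kappa2(v_0-f)^2\le A+1 .
\]
Let $\psi$ be $v_0$ times a smooth function of $|dv_0|_{g_1}$ that equals $1$ below $L$ and $0$ above $2L$. For large $\kappa$ and $L$, depending on $V,A,\theta$,
\begin{equation}\label{psiest}
\|\psi-1_S\|_{L^1}\le2\theta,\qquad|d\psi|\le C(1+a_0),
\end{equation}
where $a_0=W_0^{-3}|\nabla^2v_0|$ is computed in $g_1$.

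Apply Lemma \ref{stretch} to $(g_1,w_1)$ and $v_0$. We obtain $(g_2,w_2)$ with $g\le g_2\le4g$, $e^{w_2}dV_{g_2}=dV_g$ and $|dw_2|\le a+a_0$. With $P=R+1+\frac18(a^2+a_0^2)\ge0$, it satisfies
\[
\Sc(g_2,w_2)\ge P+\tfrac18(a^2+a_0^2)-C+\dv Z
\]
for a vector field $Z$ with $|Z|\le C$. From now on, norms are taken in $g_2$.

\emph{Step 2: a weight.} For $K=2\sup|Z|^2+1$, the operator in
\[
-\Delta_{w_2}\rho+(P+\dv Z+K)\rho=1
\]
is coercive. So there is a positive solution. Testing with $\rho$, and then with $\min(\rho,t)$ for $t\le1$, gives
\begin{equation}\label{rhoest}
\int|d\rho|^2+P\rho^2+\rho^2\le C,\qquad\int_{\{\rho<t\}}|d\rho|^2\le Ct .
\end{equation}
For $w=w_2+\frac12\log\rho$, formula \eqref{shift} gives
\[
\Sc(g_2,w)\ge\rho^{-1}-C+\tfrac18(a^2+a_0^2)+\tfrac34|d\log\rho|^2 .
\]

\emph{Step 3: the prescribed curvature.} Let $\beta$ be a cutoff that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For small $\sigma,t>0$, put
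\[
\lambda=\sigma(\rho^{-1/2}+t^{-1/2}),\qquad h=\lambda\big(1-2\psi\beta(\rho/t)\big).
\]
On $\{\rho\le2t\}$ we have $\lambda\le3\sigma\rho^{-1/2}$, and elsewhere $h=\lambda$. By \eqref{psiest}, we can fix $\sigma\le\frac14$, independently of $t$, so that
\[
2|dh|\le C\sigma\rho^{-1/2}\big(|d\log\rho|+1+a_0\big)\le\tfrac1{4\rho}+\tfrac14|d\log\rho|^2+1+\tfrac1{16}a_0^2 .
\]
Also $\frac3{4\rho}+h^2\ge\lambda^2\ge\sigma^2/t$. So there is $t_0=t_0(n,V,A,\theta)\le1$ such that, for $t\le t_0$,
\begin{equation}\label{Qest}
\Sc(g_2,w)+h^2-2|dh|\ge\tfrac12\lambda^2+\tfrac1{48}|dw|^2 .
\end{equation}
We also require $t_0^{1/2}A\le\sigma\theta$.

Among the $m$ intervals $[s,4s)$ with $s=4^{-j}t_0$ and $1\le j\le m$, one has $|\{s\le\rho<4s\}|\le V/m$. By \eqref{rhoest} and the coarea formula, some regular value $t\in[s,2s)$ satisfies $t^{1/2}|\{\rho=t\}|\le Cm^{-1/2}$. Fix $m$ so large that
\begin{equation}\label{level}
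|\{t\le\rho\le2t\}|\le\theta,\qquad t^{1/2}|\{\rho=t\}|\le\sigma\theta .
\end{equation}

Put $S'=S\cap\{\rho\ge t\}$ and $\chi=\beta_1(\psi)\big(1-\beta(\rho/t)\big)$, where $\beta_1$ rises from $0$ to $1$ on $[\frac13,\frac23]$. Since $t\ge4^{-m}t_0$, assertions (1) and (2) follow from \eqref{psiest}, \eqref{rhoest} and \eqref{level}.

\emph{Step 4: the discarded part.} Let $E$ minimize $\mathcal A$ for $(g_2,w,h)$ among all subsets of $M$, and let $E_0=S\setminus S'$. The density of the bulk term is
\[
h\rho^{1/2}=\sigma\big(1+\sqrt{\rho/t}\big)\big(1-2\psi\beta(\rho/t)\big).
\]
The function $\psi\beta(\rho/t)-1_{E_0}$ is supported in $\{\rho\le2t\}$, and its $L^1$ norm is at most $3\theta$. So $\mathcal A(E)\le\mathcal A(E_0)$ gives
\[
\sigma^{-1}\int_{\partial E}e^w+|E\triangle E_0|\le\sigma^{-1}\int_{\partial E_0}e^w+18\theta\le C(n)\theta .
\]
The last step uses $\rho\le t$ on $\partial E_0$, \eqref{level}, and the choice of $t_0$. Finally, $\lambda^{-1}\le\rho^{1/2}/\sigma\le2e^w/\sigma$. Corollary \ref{fill} and \eqref{Qest} give $|\int_E\omega_F|\le C(n)\theta$, and (3) follows.
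\end{proof}

\section{Almost Isometric Coordinates}\label{s:coord}

In this section and the next, $M_i$ is a sequence of closed oriented $n$-manifolds with $R\ge-1$ and $|M_i|\le V$. Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $i$, and the phrase ``almost all $i$'', refer to this ultrafilter. ``Bounded'' means bounded independently of $i$ for almost all $i$. We usually omit the index.

A sequence of sets $S_i\subset M_i$ is \emph{tame} if $\Per(S_i)$ is bounded. A \emph{cutoff} is a sequence of smooth functions $\chi_i:M_i\to[0,1]$ with $\int|d\chi_i|^2$ bounded. We often use the following consequence of the coarea formula. If $S$ is tame, and $f$ is a bounded vector valued function with $\int_S|df|$ bounded, then $S$ can be \emph{sliced} into finitely many tame pieces on which $f$ has arbitrarily small oscillation.

Tame sets form a Boolean algebra with the finitely additive measure $\bm(S)=\lim|S_i|$. On the Stone space of this algebra, $\bm$ extends to a finite measure, and every measurable set can be approximated in measure by tame sets. For a sequence $F$ of admissible maps, the set function $S\mapsto\lim\int_{S_i}\omega_{F_i}$ is dominated by $\bm$. It therefore has a density $j_F$ with $|j_F|\le1$. Let $\bE$ be the essential union of the sets $\{j_F\ne0\}$. Up to a null set, $\bE$ is a union of countably many of them.

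\begin{prop}\label{hess}
Let $\bA\subset\bE$ be measurable, let $\eta>0$, and let $v_i\in C^2(M_i)$ have $\sup|\dv Y|$ bounded. Then there are a cutoff $\chi$ and a tame set $S\subset\{\chi=1\}$ such that
\[
\bm(\bA\triangle S)<\eta,\qquad\lim|\{\chi>0\}\setminus S|<\eta,
\]
and $\int_{\{\chi>0\}}(|R|+W^{-6}|\nabla^2v|^2)$ is bounded.
\end{prop}
\begin{proof}
Up to measure $\eta/2$, the set $\bA$ is a finite disjoint union of sets $\bA_l$ on which some $j_{F_l}\ge c>0$. Choose tame $S_l$ with $\bm(\bA_l\triangle S_l)<\theta$, and let $S_l',\chi_l$ be given by Proposition \ref{thick}. By its assertion (3),
\[
c\,\bm(\bA_l\setminus S_l')\le\int_{\bA_l\setminus S_l'}j_{F_l}\,d\bm\le2\theta .
\]
Let $S=\{\sum\chi_l>s\}$, with $s\in(\frac12,1)$ chosen by the coarea formula. Let $\chi=\beta(\sum\chi_l)$, where $\beta(0)=0$ and $\beta=1$ on $[\frac12,\infty)$. These have the required properties when $\theta$ is small.
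\end{proof}

\begin{prop}\label{chart}
Let $\bA\subset\bE$ have positive measure, and let $\e>0$. Then there are bounded smooth maps $u_i:M_i\to\R^n$, a cutoff $\chi^*$, and a tame set $S^*\subset\{\chi^*=1\}$ with $\bm(\bA\cap S^*)>0$, such that $u$ is $\e$-isometric on the support of $\chi^*$ and $\int_{\{\chi^*>0\}}(|R|+|\nabla^2u|^2)$ is bounded.
\end{prop}
\begin{proof}
After shrinking $\bA$, we may assume that $\theta=\int_{\bA}j_F\,d\bm>0$ for some $F$. Put $B_0=1$, and choose $L_1,\dots,L_n\ge1$ in turn so that, with $B_j=\prod_{l\le j}2L_l$,
\[
4VB_{j-1}/L_j<\theta/(8n).
\]
Put $\eta=\theta/(8nB_n)$, and choose a tame $S_0$ with $\bm(\bA\triangle S_0)<\eta$. We replace the components of $F$ one at a time. Write $\omega_j=du^1\wedge\dots\wedge du^j\wedge dF^{j+1}\wedge\dots\wedge dF^n$.

Suppose that $S_{j-1}$ is tame and that $|du^l|\le2L_l$ on it for $l<j$. Let $u^j=L_jv$, where $\dv Y=\kappa(v-F^j/L_j)$ and $\kappa$ is a large constant. Then $|u^j|\le1$, and $u^j$ minimizes
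\[
\int L_j\Big(\sqrt{L_j^2+|du|^2}-L_j\Big)+\tfrac\kappa2(u-F^j)^2 .
\]
Comparison with $F^j$ gives
\begin{equation}\label{reg}
\int(u^j-F^j)^2\le V/\kappa,\qquad\int_{\{|du^j|\ge L_j\}}|du^j|\le2V/L_j .
\end{equation}
Split $u^j-F^j$ into its truncation at $\pm\tau$ and the remainder. Apply Stokes' theorem to the first part and \eqref{reg} to the second:
\[
\Big|\int_{S_{j-1}}(\omega_j-\omega_{j-1})\Big|\le B_{j-1}\Big(\tau\Per(S_{j-1})+\frac{(L_j+1)V}{\kappa\tau^2}+\frac{2V}{L_j}\Big).
\]
Choose $\tau$ and then $\kappa$ so that the first two terms contribute less than $\theta/(8n)$.

Proposition \ref{hess}, applied to $\bA$, $\eta$ and $v$, gives a cutoff $\chi_j$ and a tame set $T_j$. Put $S_j=S_{j-1}\cap T_j\cap\{|du^j|<\ell\}$. By the Hessian bound on $T_j$, we can choose $\ell\in[L_j,2L_j]$ so that $S_j$ is tame. Since $\bm(S_0\setminus T_j)<2\eta$,
\[
\lim\int_{S_{j-1}\setminus S_j}|\omega_j|\le B_{j-1}\big(2L_j\eta+2V/L_j\big).
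\]
Each step thus loses at most $3\theta/(8n)$, and so $\lim\int_{S_n}\omega_n\ge\theta/2$.

Write $\omega_n=J\,dV$ and $\mathcal G=(\langle du^j,du^l\rangle)$, so that $\det\mathcal G=J^2$. On $S_n$ we have $|J|\le B_n$. Hence $S_n\cap\{J\ge\theta/(4V)\}$ has limiting volume at least $\theta/(4B_n)>\eta$. On this set $\mathcal G$ ranges in a fixed compact set of positive matrices.

Slice $S_n$ by $(\mathcal G,J)$. Among the pieces that contain a point with $J\ge\theta/(4V)$, some piece $S^*$ meets $\bA$ in positive measure. Let $(\mathcal G_0,J_0)$ be the value at such a point. Put $\chi^*=\beta(\mathcal G,J)\prod\chi_j$, where $\beta$ is supported near $(\mathcal G_0,J_0)$ and equals $1$ on the range of $S^*$. If the slicing is fine enough, the map $\mathcal G_0^{-1/2}u$ has the required properties.
\end{proof}

\section{Injectivity of the Coordinates}\label{s:inj}

\begin{defn}
A tame set is \emph{$\e$-Euclidean} if it is a finite disjoint union of tame sets $S^a$ with the following property. There are bounded smooth maps $u^a$ that are $\e$-isometric and injective on $\overline{S^a}$, and $\int_{S^a}(|R|+|\nabla^2u^a|^2)$ is bounded.
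\end{defn}

Tame subsets and finite unions of $\e$-Euclidean sets are $\e$-Euclidean. This section proves the following.

\begin{prop}\label{inj}
Every $\bA\subset\bE$ of positive measure meets some $\e$-Euclidean set in positive measure.
\end{prop}

The idea is as follows. On a trivial covering of $\R^n$, the normalized harmonic oscillator has one zero mode for each sheet and no spectrum in $(0,2)$. At very small scales our immersion is a trivial covering. If the sheets are mixed at a larger scale, then an eigenvalue must cross the gap in between. We use Proposition \ref{hess} to show that this rarely happens.

\subsection{The oscillator on an immersed domain}
Let $\cO$ be a compact smooth domain, and let $u:\cO\to\R^n$ be a local diffeomorphism. Give $\cO$ the flat metric $u^*g_{\mathbb E}$, with derivative $\partial$ and volume $\sigma$. Let $k(y)$ be the number of points over $y$. For a function $\phi$ on $\cO$, put $\langle\phi\rangle(y)=(\sum_{u(x)=y}|\phi(x)|^2)^{1/2}$. For $y\in\R^n$ and $r>0$, set $z=(u-y)/r$ and
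\[
\cL_{y,r}=-\Delta_z+|z|^2-n=\sum_j\mathsf a_j^*\mathsf a_j,\qquad\mathsf a_j=\partial_{z_j}+z_j .
\]
This operator acts on $L^2(\cO,dz)$ with Dirichlet conditions.

Let $p_t$ be the heat kernel of the same operator on $\R^n$. Then $p_{2t}(z,z)$ is a Gaussian with integral $(1-e^{-4t})^{-n}$. Fix $t$ large and then $\tau\in(0,1)$ small, depending only on $n$, so that
\[
q(z)=e^{2t\tau}p_{2t}(z,z)\qquad\text{satisfies}\qquad1\le\int q\le1.01 .
\]

\begin{lem}\label{osc}
\begin{enumerate}
\item If $\phi$ is a combination of eigenfunctions of $\cL_{y,r}$ with eigenvalues at most $\tau$, then $\langle\phi\rangle^2\le q(z)\|\phi\|^2$.
\item For $B\in H^1_0(\cO;\R^n)$,
\[
\Big\|\sum_j\mathsf a_j^*B_j\Big\|^2\ge2\|B\|^2-\sum_{j<l}\|\mathsf a_lB_j-\mathsf a_jB_l\|^2 .
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) A Brownian path in $\R^n$ lifts uniquely from each point of a fiber until the lift hits $\partial\cO$, and distinct lifts stay distinct. The Feynman--Kac formula therefore gives $\langle e^{-t\cL}\phi'\rangle(z)\le\int p_t(z,z')\langle\phi'\rangle(z')\,dz'$. Take $\phi'=e^{t\cL}\phi$ and use Cauchy--Schwarz.

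(2) The $\mathsf a_j$ commute and $[\mathsf a_l,\mathsf a_j^*]=2\delta_{jl}$. So for compactly supported smooth $B$, the left side equals $2\|B\|^2+\sum_{j,l}(\mathsf a_lB_j,\mathsf a_jB_l)$. The inequality follows, and it extends to $H_0^1$ by density.
\end{proof}

Call $y\in u(\cO)$ \emph{$r_0$-bad} if $\tau$ is an eigenvalue of $\cL_{y,r}$ for some $r\le r_0$. Let $\mathcal B(r_0)$ be the set of such points. Suppose that $y\notin u(\partial\cO)\cup\mathcal B(r_0)$ and $k(y)\ge1$. Gaussians on the sheets over $y$ show that the $k(y)$-th eigenvalue tends to $0$ as $r\to0$. It is continuous in $r$ and never equals $\tau$. Hence
\begin{equation}\label{count}
\cL_{y,r_0}\text{ has at least }k(y)\text{ eigenvalues below }\tau .
\end{equation}

\subsection{Few centers are bad}
Let $u,\chi^*,S^*$ be given by Proposition \ref{chart}, and replace $\bA$ by $\bA\cap S^*$. Let $\eta>0$. Apply Proposition \ref{hess} with $v=0$, and multiply the resulting cutoff by $\chi^*$ to obtain $\chi_0$. Let $\cO=\{\chi_0\ge s\}$, where $s\in(\frac12,\frac23)$ is a regular value chosen so that $\cO$ is tame. Composing $\chi_0$ with a suitable function gives a cutoff $\chi$ supported in the interior of $\cO$. We have
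\begin{equation}\label{Oprop}
\bm(\bA\triangle\cO)\le2\eta,\qquad\lim|\cO\cap\{\chi\ne1\}|\le2\eta .
\end{equation}

\begin{lem}\label{bad}
There are $\e_0(n)>0$ and $C_*(n,\e)$ with the following property. If $\e\le\e_0$, then there is $r_0>0$ such that $|\mathcal B(r_0)|\le C_*\eta$ for almost all $i$.
\end{lem}
\begin{proof}
Suppose not. Then there are $r_{0,i}\to0$ with $|\mathcal B(r_{0,i})|>C_*\eta$ for almost all $i$. Let $K=K(n)$ be a large constant, fixed at the end. By Vitali's lemma there are finitely many pairs $(y_\alpha,r_\alpha)$, with $r_\alpha\le r_{0,i}$, such that $\tau$ is an eigenvalue of $\cL_{y_\alpha,r_\alpha}$, the balls $B(y_\alpha,3Kr_\alpha)$ are disjoint, and
\[
\cM:=\sum r_\alpha^n\ge\eta/\e^2 .
\]
This determines $C_*$. The sum $\cM$ is bounded because $u$ is. Below, $C$ and $c$ depend only on $n$, and $\e_1=\e+e^{-cK^2}$.

\emph{Step 1: a model function.} Let $\phi_\alpha$ be a normalized eigenfunction for $\tau$. By Lemma \ref{osc}, $\langle\phi_\alpha\rangle^2\le q$. The Caccioppoli inequality then bounds the $H^1$ norm of $\phi_\alpha$ on $\{|z|\ge K/2\}$ by $Ce^{-cK^2}$. Multiply $\phi_\alpha$ by a function of $z$ that equals $1$ on $\{|z|\le K/2\}$ and is supported in $\{|z|<K\}$. In the variable $z$, the result $\varphi_\alpha$ satisfies
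\begin{equation}\label{model}
\Delta\varphi_\alpha=f_\alpha+f_\alpha',\qquad f_\alpha=(|z|^2-n-\tau)\varphi_\alpha,\qquad\|f'_\alpha\|+\big|\|\varphi_\alpha\|-1\big|\le C\e_1 .
\end{equation}
Moreover $|\varphi_\alpha|+|f_\alpha|\le C$ and $\|f_\alpha\|+\|\partial\varphi_\alpha\|\le C$. Put
\[
\varphi=\sum r_\alpha^2\varphi_\alpha,\qquad f=\sum f_\alpha,\qquad f'=\sum f'_\alpha .
\]
Then $\Delta\varphi=f+f'$ in the flat metric of $\cO$. Extended by zero, $\varphi$ and $f$ are Lipschitz on $M$.

\emph{Step 2: a global solution.} Choose a positive $1$-Lipschitz function on $\R^n$ that is at most $r_{0,i}$ and equals $r_\alpha$ on $B(y_\alpha,2Kr_\alpha)$. Let $s$ be its composition with $u$. By Lemma \ref{pmc}, solve on all of $M$
\[
\dv Y=H:=f+A_0e+v,\qquad e=\max\Big(-1,\min\Big(1,\frac{v-\varphi}{s^2}\Big)\Big),
\]
where $A_0=A_0(n)\ge\sup|f|$ is large. The maximum principle gives $|v|+|H|\le C$. Where $|e|=1$ we have $(f+A_0e)(v-\varphi)\ge0$. So testing with $v$ gives
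\[
\int_M|dv|^2/W+v^2\le CVr_{0,i}^2\to0 .
\]
Thus $v$ and $Y$ tend to zero in $L^2$. So does $\partial\varphi$.

Since $H$ is bounded, Proposition \ref{hess} applies to $\bA$, $\eta$ and $v$. Let $\chi_v$ be the resulting cutoff, and put $\chi_1=\chi\chi_v\beta$. Here $\beta=1$ where $|dv|\le\delta e^{-m}$, $\beta=0$ where $|dv|\ge\delta$, and $\beta$ is affine in $\log|dv|$ in between. Then $|d\beta||dv|\le|\nabla^2v|/m$. We can therefore fix $\delta\le\e$ and $m$, independently of $i$, so that
\begin{equation}\label{logcut}
\int|\partial\chi_1|^2|\partial v|^2+\delta^2\int_\cO|\nabla^2u|^2\le\eta .
\end{equation}
Also $\int|d\chi_1|^2$ is bounded, and $\lim|\cO\cap\{\chi_1\ne1\}|\le5\eta$. Recall that $\eta\le\e^2\cM$.

\emph{Step 3: the solution follows the model.} Integrals and norms now refer to the flat metric. On the support of $\chi_1$, the equation for $v$ reads $\dv(\mathbf a\,\partial v)=\mathbf jH$, with $|\mathbf a-I|+|\mathbf j-1|\le C\e$. Subtract the equation for $\varphi$ and test with $\chi_1^2e$:
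\[
\int(\mathbf a\,\partial v-\partial\varphi)\cdot\partial(\chi_1^2e)+\chi_1^2e\,(\mathbf jH-f-f')=0 .
\]
The terms containing $\partial\chi_1$ tend to zero by Step 2, and so does the term containing the summand $v$ of $H$. On $U=\{|e|<1\}$ we have $\partial e=s^{-2}\partial(v-\varphi)-2e\,\partial s/s$, and $\partial e=0$ almost everywhere outside $U$. On $U$,
\[
(\mathbf a\,\partial v-\partial\varphi)\cdot\partial e\ge\frac{|\partial(v-\varphi)|^2}{2s^2}-Ce^2-C\e^2\frac{|\partial\varphi|^2}{s^2}.
\]
The term $Ce^2$ is absorbed by $A_0e^2$. By Step 1 we obtain, for almost all $i$,
\begin{equation}\label{follow}
\int\chi_1^2\Big(e^2+1_U\frac{|\partial(v-\varphi)|^2}{s^2}\Big)\le C\e_1^2\cM .
\end{equation}
In particular, the set $\mathcal Z=\cO\cap(\{\chi_1\ne1\}\cup\{|e|=1\})$ has $\sigma(\mathcal Z)\le C\e_1^2\cM$.

\emph{Step 4: a vector field with compact support.} Put $b=\chi_1\partial v$. In the coordinates $u$, the Christoffel symbols of $g$ are bounded by $C|\nabla^2u|$. So on the support of $\chi_1$,
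\[
|\Delta v-H|\le C\e|\partial^2v|+C\delta|\nabla^2u| .
\]
With \eqref{logcut} and \eqref{follow}, this gives
\[
\|\curl b\|+\|\dv b-f\|\le C\e\|\partial b\|+C\e_1\sqrt\cM .
\]
Since $b$ has compact support in the interior of a flat manifold, $\|\partial b\|^2=\|\dv b\|^2+\|\curl b\|^2$. For small $\e$, it follows that $\|\partial b\|^2\le C\cM$. Hence
\[
\int_\cO|\partial b|^2+\e_1^{-2}\Big(|\curl b|^2+|\dv b-f|^2+1_{\mathcal Z}+1_{\cO\setminus\mathcal Z}\frac{|b-\partial\varphi|^2}{s^2}\Big)\le C\sum r_\alpha^n .
\]
For some $\alpha$, the integral over $u^{-1}(B(y_\alpha,2Kr_\alpha))$ is therefore at most $Cr_\alpha^n$. Pass to the variable $z$ of this ball. Replace $b$ by $b/r_\alpha$, and write $\varphi,f$ for $\varphi_\alpha,f_\alpha$. On $\{|z|<2K\}$ we then have
\begin{equation}\label{oneball}
\|\partial b\|\le C,\qquad\|\curl b\|+\|\dv b-f\|+|\mathcal Z|^{1/2}+\|b-\partial\varphi\|_{L^2(\cO\setminus\mathcal Z)}\le C\e_1 .
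\end{equation}

\emph{Step 5: the gap.} The function $\langle b\rangle$ on the Euclidean ball $\{|z|<2K\}$ has gradient bounded by $C$ in $L^2$. Its $L^2$ norm outside the small set $z(\mathcal Z)$ is at most $C$. By the Poincar\'e--Sobolev inequality, its $L^{2n/(n-2)}$ norm is at most $C$. Hence $\int_{\mathcal Z}|b|^2\le C\e_1^{4/n}$, and so $\|b\|^2\le\|\partial\varphi\|^2+C\e_1^{2/n}$. On the other hand, by \eqref{model} and \eqref{oneball},
\[
\int b\cdot\partial\varphi=-\int\varphi\dv b=\|\partial\varphi\|^2+O(\e_1).
\]
Therefore $\|b-\partial\varphi\|\le C\e_1^{1/n}$ on all of $\{|z|<2K\}$.

Cut $b$ off between $|z|=K$ and $|z|=2K$, where $\varphi=0$. The norms of $b-\partial\varphi$, $\curl b$ and $\dv b-f$ remain at most $C\e_1^{1/n}$. The field $B=b+z\varphi$ lies in $H^1_0(\cO;\R^n)$ and satisfies
\begin{align*}
\textstyle\sum_j\mathsf a_j^*B_j&=\tau\varphi+(f-\dv b)+z\cdot(b-\partial\varphi),\\
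\mathsf a_lB_j-\mathsf a_jB_l&=\partial_lb_j-\partial_jb_l+z_l(b-\partial\varphi)_j-z_j(b-\partial\varphi)_l,\\
\|B\|^2&=\textstyle\sum_j\|\mathsf a_j\varphi\|^2+O(\e_1^{1/n})=\tau+O(\e_1^{1/n}).
\end{align*}
Choose $K$ large and then $\e_0$ small, so that $K\e_1^{1/n}$ is small in terms of $n$. Lemma \ref{osc}(2) gives $\tau^2\ge2\tau-CK\e_1^{1/n}$. This contradicts $0<\tau<1$.
\end{proof}

\subsection{Separation of the sheets}

\begin{proof}[Proof of Proposition \ref{inj}]
We may assume that $\e\le\e_0$. We have $k(y)\le2\sum_{u(x)=y}\chi^*(x)$, and the gradient of this sum is bounded in $L^1(\R^n)$. By the Sobolev inequality, $\|k\|_{L^{n/(n-1)}}$ is bounded independently of $\eta$. So for small $\eta$, Lemma \ref{bad} and \eqref{Oprop} give an $r_0$ with
\[
\int_{\mathcal B(r_0)}k\le\tfrac1{100}\sigma(\cO).
\]

For $y\in\R^n$, let $\Phi_y$ be the vector formed by an orthonormal basis of eigenfunctions of $\cL_{y,r_0}$ with eigenvalues below $\tau$. By Lemma \ref{osc}(1),
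\begin{equation}\label{fiber}
\langle\xi\cdot\Phi_y\rangle^2\le q(z)\quad\text{for every unit vector }\xi .
\end{equation}
In particular, $|\Phi_y|^2\le q(z)$. So the number of components of $\Phi_y$ is bounded, and $\Phi_y$ is bounded in $L^\infty\cap H^1$, uniformly in $y$ and $i$. By \eqref{count},
\[
\int_{\R^n}\int_\cO\big(q(z)-|\Phi_y|^2\big)\,dz\,dy\le1.01\,\sigma(\cO)-\int_{\R^n\setminus\mathcal B(r_0)}k\le\tfrac1{50}\sigma(\cO).
\]
Fix $K_1(n)$ with $\int_{|z|\le K_1}q\ge\frac12$, and put
\[
G_y=\{x\in\cO:|z|\le K_1,\ |\Phi_y|^2\ge0.9\,q(z)\}.
\]
By Markov's inequality, $\int\int_{G_y}q\,dz\,dy\ge0.3\,\sigma(\cO)$. Hence $\int\sigma(G_y)\,dy\ge c(n)r_0^n\sigma(\cO)$. Averaging over translates of the lattice $3K_1r_0\mathbb Z^n$, we find a translate for which the disjoint sets $G_y$ have total volume at least $c(n)\sigma(\cO)$. Since $u$ is bounded, only boundedly many of them are nonempty.

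For each such $y$, slice $\cO$ finely by $(u,\Phi_y)$, and keep the pieces that meet $G_y$. Suppose that the closure of such a piece contained two distinct points with the same image. At both points, $\Phi_y$ would be close to one vector $\xi_0$ with $|\xi_0|^2\ge0.8\,q(z)$. For $\xi=\xi_0/|\xi_0|$, this would give $\langle\xi\cdot\Phi_y\rangle^2\ge1.5\,q(z)$, contrary to \eqref{fiber}. So $u$ is injective on the closure of each piece.

The union of these pieces is an $\e$-Euclidean subset of $\cO$ of measure at least $c(n)\bm(\cO)$. By \eqref{Oprop}, it meets $\bA$ in positive measure when $\eta$ is small.
\end{proof}

\section{Proofs of the Main Results}\label{s:proofs}

We first prove a sequential statement, which needs no diameter bound.

\begin{thm}\label{seq}
Let $M_i$ be closed oriented $n$-manifolds with bounded volume and bounded $\|R^-\|_{L^{n/2}}$, and let $\e>0$. Then there is an $\e$-Euclidean set $\Omega$ such that $|\lim\int_S\omega_F|\le\e$ for every tame $S$ disjoint from $\Omega$ and every admissible $F$.
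\end{thm}
\begin{proof}
Suppose first that $R\ge-1$. By Proposition \ref{inj}, the essential union of all $\e$-Euclidean sets contains $\bE$. So a finite union $\Omega$ of them has $\bm(\bE\setminus\Omega)<\e$. The claim follows, since $|j_F|\le1$ and $j_F=0$ outside $\bE$.

In general, choose a smooth $\mathcal R\ge R^-$ with bounded $L^{n/2}$ norm, and solve
\[
-\tfrac{4(n-1)}{n-2}\Delta f+f^{\frac{n+2}{n-2}}=(1+\mathcal R)f .
\]
The constant $1$ is a subsolution and large constants are supersolutions, so there is a solution $f\ge1$. Testing with $f$ bounds $\int|df|^2+f^{2n/(n-2)}$. The metric $\tilde g=f^{4/(n-2)}g\ge g$ has bounded volume, and
\[
\tilde R+1=f^{-4/(n-2)}(R+1+\mathcal R)\ge0 .
\]
Maps that are admissible for $g$ are admissible for $\tilde g$. Choose a tame sublevel set $T=\{f\le\ell\}$, with $\ell$ bounded and $|M\setminus T|_g\le\e/2$. The two metrics are uniformly equivalent on $T$, so they have the same tame subsets of $T$.

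Let $\tilde\Omega$ be given by the first case for $\tilde g$ and $\e/3$, and put $\Omega=\tilde\Omega\cap T$. Slice $\Omega$ by $f$, and rescale each map by a constant so that it becomes $\e$-isometric for $g$. On $T$, the two Hessians of a map $u$ differ by $O(|du||df|)$, and $|R|\le C(|\tilde R|+1)+\mathcal R$. So $\Omega$ is $\e$-Euclidean for $g$. For the last assertion, split $S$ into $S\cap T$ and $S\setminus T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the conclusion fails for $M_i\in\mathcal N(n,\Lambda,V,D)$ with $A=i$. Apply Theorem \ref{seq} with $\e/5$, obtaining $\Omega=\bigsqcup S^a$.

Mollify the functions $1_{S^a}$ by one positive linear smoothing operator that preserves constants and has very small range. Take superlevel sets at regular values in $(\frac12,\frac34)$, chosen by the coarea formula. These are disjoint compact smooth domains with bounded boundary area, and they differ from the $S^a$ by volume $o(1)$. The maps $u^a$ remain embeddings on them, and the integral bounds persist. After translating the images apart, we obtain domains $\Omega_i$ satisfying (1) and (2) with a bounded constant. So (3) must fail: $Z_i=M_i\setminus\Omega_i$ has $\dF(Z_i,0)\ge\e$ for almost all $i$.

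By Wenger's theorem, the $Z_i$ converge along the ultrafilter to a current $T$ with $\mathbf M(T)\ge\e$. Choose disjoint compact sets $K_a$ and $1$-Lipschitz tuples $\pi^a$ with $\sum T(1_{K_a},\pi^a)>\frac34\e$. For small $\delta\le1$, the functions $\psi_a=(1-\dist(\cdot,K_a)/\delta)_+$ have supports at mutual distance at least $\delta$, and $\sum T(\psi_a,\pi^a)>\frac34\e$.

Embed $Z_i$ and $T$ in a common space that nearly realizes their flat distance, and extend the $\pi^a$ to that space. For almost all $i$,
\[
\sum_a\int_{Z_i}\psi_a\,\omega_{\pi^a}>\tfrac34\e .
\]
By the coarea formula, there is a level $s$ for which the sets $S_a=Z_i\cap\{\psi_a>s\}$ are tame and $\sum\int_{S_a}\omega_{\pi^a}>\e/2$.

On $S_a$, put $F^j=\dist(\pi^a_j+c_j,2\delta\mathbb Z)$. These functions are $1$-Lipschitz on $\bigcup S_a$ with values in $[0,\delta]$, and we extend them to $M_i$ with the same properties. On $S_a$ we have $\omega_F=\pm\omega_{\pi^a}$, where the sign depends only on the cube of the grid $\delta\mathbb Z^n$ that contains $\pi^a+c$. For a suitable $c$, the coarea formula shows that the sets $S^\pm$ on which each sign occurs are tame. One of them has $|\int_{S^\pm}\omega_F|>\e/4$. After mollifying $F$, this contradicts Theorem \ref{seq}.
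\end{proof}

\begin{proof}[Proof of Corollary \ref{cubes}]
Apply Theorem \ref{main} with $\e/2$, and put $U=u(\Omega)$. Divide $\R^n$ into cubes $Q$ of side $r$, in general position with respect to $\partial U$. The cubes with $|\partial U\cap Q|>c(n)\e r^{n-1}$ have total volume at most $CAr/\e$; discard them. For every other cube, the relative isoperimetric inequality gives
\[
\min(|Q\cap U|,|Q\setminus U|)\le C(n)\,r\,|\partial U\cap Q|\le\e r^n .
\]
Discard the cubes for which the minimum is $|Q\cap U|$. They contain volume at most $CAr$ of $U$. The preimages of the remaining cubes are the required sets. For small $r$, the discarded part of $\Omega$ has volume less than $\e/2$, and this bounds its contribution to the flat distance.
\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
Pass to a subsequence whose currents $T_i$ converge to $T$ in flat norm, in one separable metric space. The maps $u_i$ are $1$-Lipschitz and bounded. Extend their components, and pass to a pointwise limit $u$. Each point of the support of $T$ is a limit of points of the $\Omega_i$, so $u$ is $1$-Lipschitz on that support. For bounded Lipschitz $f$,
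\begin{equation}\label{push}
T(f\circ u,u)=\lim T_i(f\circ u_i,u_i)=\lim\int_{u_i(\Omega_i)}f\,dy .
\end{equation}
With $f=1$, we get $\mathbf M(T)\ge T(1,u)=\lim\mathbf M(T_i)\ge\mathbf M(T)$. So the volumes converge.

The same equality holds for $Ou$ with $O\in SO(n)$. Thus, at almost every point, the covectors $d(Ou)^j$ maximize the determinant among covectors of norm at most one. Each of them therefore has norm exactly one. Letting $O$ range over a countable dense set shows that $du$ is an isometry from the tangent space to $\R^n$. Finally, \eqref{push} shows that $u_\#\|T\|$ is at most Lebesgue measure. By the area formula, the multiplicity is one almost everywhere.
\end{proof}

\end{document}
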